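\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{titlesec}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\renewcommand{\thesection}{\Roman{section}}
\titleformat{\section}[block]{\normalfont\Large\bfseries\centering}{\thesection.}{0.5em}{}
\titleformat{\subsection}[block]{\normalfont\large\bfseries\centering}{\thesubsection.}{0.5em}{}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{itheorem}{Theorem}
\newtheorem{iquestion}[itheorem]{Question}
\renewcommand{\theitheorem}{0.\arabic{itheorem}}
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A.\arabic{alemma}}
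\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\ed}{\operatorname{ed}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}

\title{\large\bfseries ESSENTIAL DIMENSION OF ISOGENIES\\ IN POSITIVE CHARACTERISTIC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of parameters needed to define an isogeny of abelian varieties over an algebraically closed field of any characteristic. We show that multiplication by $m$ is incompressible for every $m\geqslant 2$, and that multiplication by a prime $\ell$ stays incompressible after every base change of degree prime to $\ell$. This settles the positive characteristic form of a conjecture of Brosnan.

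More generally, for $\ell$ different from the characteristic, the essential $\ell$-dimension of a separable isogeny is at least half the $\ell$-rank of its kernel. This determines the essential dimension of all separable isogenies of supersingular abelian varieties. For $m$ prime to the characteristic, we also prove that a base change lowering the essential dimension of multiplication by $m$ by $c$ has degree divisible by $m^c$. The proofs apply fixed point theorems to a cyclic fibre power of a compression.

\bigskip
\noindent\textsc{2020 Mathematics Subject Classification:} 14K02, 14G17, 14L30, 14F20, 14C40

\smallskip
\noindent\textsc{Keywords:} essential dimension, isogenies, abelian varieties, fixed point theorems.
\end{abstract}

\section*{\normalfont\textsc{Introduction}}

The essential dimension $\ed$ of a finite cover, introduced by Buhler and Reichstein \cite{BR97}, is the least dimension of a variety from which the cover is birationally pulled back. Its essential $\ell$-dimension $\ed_\ell$ is the least value that can be reached after a generically finite base change of degree prime to $\ell$. The cover is called \emph{incompressible}, respectively \emph{$\ell$-incompressible}, when this number equals the dimension of its base. The classical lower bounds come from ramification. Separable isogenies, being unramified covers of proper varieties, are therefore a basic test case.

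Brosnan conjectured that multiplication by a prime $\ell$ on an abelian variety in characteristic zero is $\ell$-incompressible \cite[Conjecture~6.1]{FS22}. For a very general abelian variety, this follows from work of Gabber \cite[Appendix]{CT02}. Fakhruddin and Saini \cite{FS22} proved it in dimension at most $3$ for a set of primes of positive density, and Farb, Kisin and Wolfson \cite{FKW24} proved it for all sufficiently large primes. Kollár and Zhuang \cite[Theorem~1]{KZ24} then showed that multiplication by $m$ is incompressible for every $m\geqslant 2$. These results all concern characteristic zero, and leave open the following question:

\begin{iquestion}\label{question}
Let $A$ be an abelian variety over an algebraically closed field of characteristic $p>0$. Is $[m]\colon A\to A$ incompressible for every $m\geqslant 2$? Is $[\ell]$ moreover $\ell$-incompressible for every prime $\ell$?
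\end{iquestion}

We answer both parts affirmatively (Theorem~\ref{brosnan}). When $p$ divides $m$, a count of differentials suffices, so the difficulty lies in the separable case. There we prove a bound for arbitrary isogenies. Our arguments do not depend on the characteristic, and we state them accordingly.

\begin{itheorem}[Theorems~\ref{isogeny} and~\ref{supersingular}]\label{intro1}
Let $\alpha\colon A\to B$ be a separable isogeny of abelian varieties over an algebraically closed field $k$. For every prime $\ell$ invertible in $k$,
\[
\ed_\ell(\alpha)\geqslant \tfrac12\rk_\ell(\ker\alpha).
\]
If $k$ has positive characteristic and $A$ is supersingular, then $\ed(\alpha)=\lceil\frac12\rk(\ker\alpha)\rceil$.
\end{itheorem}

A base change of degree divisible by $\ell$ can lower the essential dimension of $[\ell]$. Our second result shows that each parameter removed costs at least one more factor $\ell$ in the degree.

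\begin{itheorem}[Theorem~\ref{accessory}]\label{intro2}
Let $A$ be an abelian variety of dimension $g$ over an algebraically closed field $k$, and let $m\geqslant 2$ be invertible in $k$. If $[m]$ has essential dimension $d$ after an extension of $k(A)$ of degree $N$, then $m^{g-d}$ divides $N$.
\end{itheorem}

The earlier methods do not extend to Question~\ref{question}. Those of \cite{FS22} and \cite{FKW24} reduce the abelian variety modulo $\ell$, which cannot be done in characteristic $p\neq\ell$. Degeneration arguments are not available over $\overline{\FF}_p$. The proof in \cite{KZ24} has two steps. The first describes the non-uniruled rational images of an abelian variety, and it holds in positive characteristic \cite[Remark~5]{KZ24}. The second bounds by $\ell n/(\ell-1)$ the rank of an abelian $\ell$-group acting faithfully on a rationally connected variety of dimension $n$ \cite[Corollary~11]{KZ24}. This bound is false in characteristic $p$. Indeed, the Fermat surface of degree $\ell\geqslant5$ carries a faithful action of $(\ZZ/\ell)^3$, and it is unirational when $p$ is odd and some power of $p$ is congruent to $-1$ modulo $\ell$ \cite{Shi74}.

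\medskip

We use no information on the geometry of the variety to which the cover descends. Suppose that $[m]$ descends along a map $f$ with fibres of positive dimension. Then $m$ points of a general fibre of $f$ can be divided by $m$ simultaneously, the only ambiguity being a common $m$-torsion point. The sum of the $m$ results is therefore well defined. This ``average'' is invariant under cyclic permutation, and it restricts to the identity on the diagonal. In Section~\ref{sec1}, we extend it to a projective scheme in which the diagonal is the only fixed component of maximal dimension. In Section~\ref{sec2}, we derive obstructions from the localization theorems in étale cohomology and in $K$-theory. Both theorems allow singularities, so no resolution is needed.

The underlying principle is classical: an automorphism of prime order of a compact complex manifold of positive dimension cannot have exactly one fixed point. It goes back to Conner and Floyd \cite{CF64}; see \cite{Hau20} and \cite[\S5]{KZ24} for algebraic versions. The use of cyclic powers comes from Steenrod's construction of his operations \cite{SE62}, and their use in incompressibility problems comes from Rost's degree formula (see \cite{Mer03}). Haution \cite{Hau26} has recently related the essential $\ell$-dimension of a finite group to the Chern numbers of the varieties on which it acts. The ingredient added here is the averaging map on the fibre power.

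\medskip

Finally, Kollár and Zhuang ask in \cite[\S4]{KZ24} for a geometric counterpart of the results of \cite{FKW24} on homology covers, and for arguments that apply to varieties of general type. In Section~\ref{applications}, we treat the pullback of $[m]$ to any projective variety mapping to $A$.

Two points are left open. For odd $\ell$, the bound on $\ed(\alpha)$ obtained in characteristic zero in \cite[Theorem~2]{KZ24} can exceed that of Theorem~\ref{intro1}, and we do not know whether it holds in characteristic $p\neq\ell$. We also do not know the best exponent in Theorem~\ref{intro2} (see Remark~\ref{exponent}).

\subsection*{\normalfont\textsc{Notation}}

Throughout, $k$ is an algebraically closed field of characteristic $p\geqslant0$. A \emph{variety} is an integral separated $k$-scheme of finite type.

For a finite abelian group $\Gamma$, we write $\rk\Gamma$ for its minimal number of generators, and we put $\rk_\ell\Gamma=\dim_{\FF_\ell}\Gamma/\ell\Gamma$. Thus $\rk\Gamma=\max_\ell\rk_\ell\Gamma$.

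When a prime $\ell\neq p$ is fixed, $H^i$ denotes étale cohomology, or group cohomology, with coefficients in $\FF_\ell$. Tate twists are trivialized. For a projective variety $X$ of dimension $n$, possibly singular, the trace identifies $H^{2n}(X)$ with $\FF_\ell$. Under this identification, a generically finite surjective morphism acts by its degree.

For an abelian variety $B$, we have $H^1(B)=\Hom(T_\ell B,\FF_\ell)$, and $H^*(B)$ is the exterior algebra on $H^1(B)$ (see \cite[Theorem~15.1]{Mil86}).

If a finite group $C$ acts on a scheme $T$, we write $H^*_C(T)$ for the cohomology of the quotient stack $[T/C]$. The properties of these groups that we need are collected in the Appendix.

\section{The cyclic power of a compression}\label{sec1}

In this section, we put a compression of an isogeny in a convenient form, and we attach to it a projective scheme with an action of a cyclic group.

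\subsection{Essential dimension and compressions}

\begin{definition}
Let $K$ be a finitely generated field over $k$ and let $E$ be a finite $K$-algebra.
\begin{enumerate}
\item[\textup{(i)}] We denote by $\ed(E/K)$ the least transcendence degree of a field $k\subset K_0\subset K$ such that $E\cong E_0\otimes_{K_0}K$ for some finite $K_0$-algebra $E_0$.
\item[\textup{(ii)}] For a prime $\ell$, we denote by $\ed_\ell(E/K)$ the minimum of $\ed(E\otimes_KL/L)$ over the finite extensions $L/K$ of degree prime to $\ell$.
\end{enumerate}
For a finite surjective morphism $\pi$ onto a variety $X$, we define $\ed(\pi)$ and $\ed_\ell(\pi)$ using the generic fibre of $\pi$.
\end{definition}

We have $\ed_\ell(\pi)\leqslant\ed(\pi)\leqslant\dim X$. For torsors, it makes no difference whether one also descends the group action (compare \cite[\S2]{BR97}):

\begin{lemma}\label{descent}
Let $K$ be a finitely generated field over $k$, let $\Gamma$ be a finite group, and let $\Spec E$ be a $\Gamma$-torsor over $K$. Let $d$ be an integer with $\ed(E/K)\leqslant d\leqslant\operatorname{trdeg}_kK$. Then $\Spec E$ is the base change of a $\Gamma$-torsor over a subfield $K_0\subset K$ of transcendence degree $d$ over $k$.

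In particular, dividing a torsor by a normal subgroup of $\Gamma$ increases neither $\ed$ nor $\ed_\ell$.
\end{lemma}

\begin{proof}
Write $E=E_0\otimes_{K_0}K$ with $\operatorname{trdeg}_kK_0\leqslant d$. After enlarging $K_0$, we may assume that it has transcendence degree $d$ and is algebraically closed in $K$. The algebra $E_0$ is étale, so its automorphism scheme is finite over $K_0$ and has the same points over $K_0$ as over $K$. The action of $\Gamma$ is therefore defined over $K_0$, and it makes $\Spec E_0$ a torsor by faithfully flat descent. The last assertion follows, since quotients commute with field extensions.
\end{proof}

\begin{notation}\label{setting}
Let $m\geqslant2$ be an integer invertible in $k$, and put $C=\ZZ/m$.

\noindent Let $\alpha\colon A\to B$ be a separable isogeny of abelian varieties whose kernel $\Gamma$ is killed by $m$.

\noindent Let $\beta\colon B\to A$ be the isogeny such that $\beta\circ\alpha=[m]$. If $\alpha=[m]$, then $\beta$ is the identity.

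\noindent For a morphism $\varphi\colon X\to B$, let $\alpha_X$ denote the $\Gamma$-torsor $X\times_BA\to X$.
\end{notation}

\begin{definition}\label{compression}
Let $\alpha$ be as in Notation~\ref{setting}, let $Z$ be a variety, and let $\varphi\colon Z\to B$ be a morphism. A \emph{smooth compression of dimension $d$} of $\alpha_Z$ consists of a dense open subset $U\subset Z$, a smooth morphism $U\to W$ to a smooth variety of dimension $d$, a $\Gamma$-torsor $Y\to W$, and a $\Gamma$-equivariant morphism
\[
\psi\colon U\times_WY\longrightarrow A\qquad\text{such that}\qquad\alpha(\psi(z,y))=\varphi(z).
\]
\end{definition}

Giving $\psi$ is the same as giving an isomorphism of torsors $U\times_WY\cong U\times_BA$.

\begin{lemma}\label{smoothing}
Let $\alpha$ be as in Notation~\ref{setting}, and let $X$ be a projective variety with a morphism to $B$. Let $L/k(X)$ be an extension of degree $N$ over which $\alpha_X$ has essential dimension at most $d$, where $d\leqslant\dim X$. Then there is a finite surjective morphism of projective varieties $\pi\colon Z\to X$ such that $\alpha_Z$ has a smooth compression of dimension $d$, and such that $\deg\pi=Nq$ with $q$ prime to $m$.
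\end{lemma}

\begin{proof}
By Lemma~\ref{descent}, the torsor over $L$ descends to a subfield $K_0$ of transcendence degree $d$, which is finitely generated over $k$. By \cite[Tag~04KM]{Stacks}, there are finite purely inseparable extensions $K_1/K_0$ and $L_1/L$, with $K_1\subset L_1$, such that $L_1/K_1$ is separably generated. The degree $q=[L_1:L]$ is $1$ or a power of $p$, so it is prime to $m$.

Let $Z$ be the normalization of $X$ in $L_1$. Choose a smooth variety $W$ with function field $K_1$ over which the torsor spreads out. The rational map $Z\dashrightarrow W$ is a smooth morphism on a dense open subset $U$. After shrinking $U$, the isomorphism of torsors over $L_1$ extends to $U$.
\end{proof}

\subsection{The averaging map}

The group $C$ acts on $m$-fold products by permuting the factors cyclically.

\begin{proposition}\label{power}
Let $m$, $C$, $\alpha$ and $\beta$ be as in Notation~\ref{setting}. Let $Z$ be a projective variety of dimension $n$ and let $\varphi\colon Z\to B$ be a morphism. Suppose given a smooth compression $(U,W,Y,\psi)$ of $\alpha_Z$ of dimension $d$, and put
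\[
c=n-d,\qquad e=n+(m-1)c.
\]
Then there exist a reduced projective $k$-scheme $T$ of pure dimension $e$ with an action of $C$, an invariant morphism $s\colon T\to A$, and an equivariant morphism $\Phi\colon T\to B^m$, such that the reduced fixed locus $F\subset T$ has the following properties.
\begin{enumerate}
\item[\textup{(i)}] There is a closed immersion $Z\subset F$ with $\dim(F\setminus Z)<n$. Moreover, $s|_Z=\beta\circ\varphi$ and $\Phi|_Z=(\varphi,\dots,\varphi)$.
\item[\textup{(ii)}] There is a smooth $C$-stable open subset $P\subset T$ with $P\cap F=U$. The conormal bundle of $U$ in $P$ is $\bigoplus_{\chi\neq1}\Omega_{U/W}\otimes\chi$, where $\chi$ runs over the nontrivial characters $C\to k^\times$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{First step: the open part.} Let
\[
P=U\times_W\cdots\times_WU\qquad(m\text{ factors}).
\]
This scheme is smooth of pure dimension $d+mc=e$, and it is closed in $U^m$ because $W$ is separated. Its fixed locus is the diagonal $U$. The conormal bundle of the diagonal is the kernel of the sum map $\Omega_{U/W}^{\oplus m}\to\Omega_{U/W}$, so it has the form stated in (ii).

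Consider the morphism
\[
P\times_WY\longrightarrow A,\qquad(z_1,\dots,z_m,y)\longmapsto\sum_{i=1}^m\psi(z_i,y).
\]
Replacing $y$ by $\gamma y$, with $\gamma\in\Gamma$, adds $m\gamma=0$ to the sum. Since $P\times_WY\to P$ is a $\Gamma$-torsor, this morphism descends to a morphism $s\colon P\to A$, which is $C$-invariant. From $\alpha\psi(z,y)=\varphi(z)$ and $m\psi(z,y)=\beta\varphi(z)$, we obtain
\begin{equation}\label{average}
\alpha\bigl(s(z_1,\dots,z_m)\bigr)=\sum_{i=1}^m\varphi(z_i),\qquad s(z,\dots,z)=\beta(\varphi(z)).
\end{equation}

\textit{Second step: the closure.} Let $T\subset Z^m\times A$ be the closure of the graph of $s$, with its reduced structure. It is projective, of pure dimension $e$, and stable under $C$, which acts trivially on $A$. The projection to $A$ extends $s$. We let $\Phi$ be the projection to $Z^m$ followed by $\varphi^m$.

By the first equality in \eqref{average}, the scheme $T$ is contained in the closed subscheme of $Z^m\times A$ defined by $\alpha(a)=\sum\varphi(z_i)$. Hence $T\to Z^m$ is finite. Moreover, the graph of $s$ is closed in $U^m\times A$, so the preimage of $U^m$ in $T$ is exactly $P$.

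The fixed locus $F$ lies over the diagonal of $Z^m$. Its part over $U$ is $P\cap F=U$. By the second equality in \eqref{average}, the closure of this part is the image of the closed immersion
\[
Z\longrightarrow Z^m\times A,\qquad z\longmapsto\bigl(z,\dots,z,\beta\varphi(z)\bigr).
\]
The part of $F$ over $Z\setminus U$ is finite over $Z\setminus U$, so it has dimension less than $n$. This proves (i) and completes the proof of (ii).
\end{proof}

\section{Two obstructions to compression}\label{sec2}

We now apply localization to the scheme $T$ of Proposition~\ref{power}. Étale cohomology will give the bound for arbitrary isogenies, and $K$-theory will give divisibility by higher powers of $m$.

\subsection{Étale cohomology}

In this subsection, $m=\ell$ is a prime different from $p$. Each group $H^i(C)$, for $i\geqslant0$, has dimension one. We fix a generator $w$ of $H^{\ell-1}(C)$. It is central, and all its powers are nonzero.

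\subsubsection*{External powers of classes of degree one}

Let $G=\ZZ/\ell$ and let $x\in H^1(G)$ be the identity character. Steenrod's external power of $x$ is a class in $H^\ell(G^\ell\rtimes C)$. Up to a nonzero scalar, its restriction to the diagonal subgroup $G\times C$ has the form
\begin{equation}\label{steenrod}
x\otimes w+\bigl(\text{terms in }H^j(G)\otimes H^{\ell-j}(C)\text{ with }j\geqslant2\bigr).
\end{equation}
This says that the Steenrod operations of negative degree vanish and that the operation of degree zero is the identity; see \cite[Chapter~VII]{SE62} or \cite[\S4.L]{Hat02}.

\begin{lemma}\label{external}
Let $B$ be a variety and let $y\in H^1(B)$. There exists a class $\St(y)\in H^\ell_C(B^\ell)$ whose restriction to the diagonal is congruent to $y\otimes w$ modulo $H^{\geqslant2}(B)\otimes H^*(C)$.
\end{lemma}

\begin{proof}
Let $B'\to B$ be a $G$-torsor of class $y$. Then $(B')^\ell\to[B^\ell/C]$ is a torsor under $G^\ell\rtimes C$. Its restriction to the diagonal $[B/C]$ is induced by the $G\times C$-torsor $B'\to[B/C]$, through the diagonal map $B'\to(B')^\ell$. We define $\St(y)$ as the pullback, by the classifying map, of the class whose restriction is \eqref{steenrod}.
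\end{proof}

\subsubsection*{The lower bound}

\begin{theorem}\label{cohomological}
Let $\alpha$ and $\beta$ be as in Notation~\ref{setting}, with $m=\ell$ prime. Let $X$ be a projective variety of dimension $n$ and let $\varphi\colon X\to B$ be a morphism. Suppose that there are classes $\omega\in H^r(A)$ and $y_1,\dots,y_t\in H^1(B)$, with $r+t=2n$, such that
\begin{equation}\label{nonzero}
\varphi^*(\beta^*\omega\cup y_1\cup\dots\cup y_t)\neq0\quad\text{in }H^{2n}(X).
\end{equation}
Then $\ed_\ell(\alpha_X)\geqslant r/2$.
\end{theorem}

\begin{proof}
Put $d=\ed_\ell(\alpha_X)$ and suppose that $2d<r$. By Lemma~\ref{smoothing}, there is a finite surjective morphism $\pi\colon Z\to X$ of degree prime to $\ell$ such that $\alpha_Z$ has a smooth compression of dimension $d$. The class \eqref{nonzero} remains nonzero on $Z$. Let $T$, $F$, $s$, $\Phi$, $c$ and $e$ be given by Proposition~\ref{power} for $(Z,\varphi\circ\pi)$. Our assumption means that
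\[
t=2n-r<2n-2d=2c.
\]
Let $\lambda\colon H^*_C(T)\to H^{*-2e}(C)$ be the trace map of Lemma~\ref{trace}.

\textit{First step: a class of small degree.} Put
\[
\eta=s^*\omega\cup\Phi^*\St(y_1)\cup\dots\cup\Phi^*\St(y_t)\in H^*_C(T),
\]
where $s^*$ is the pullback by the morphism $[T/C]\to A$ induced by $s$. The degree of $\eta$ is
\[
r+\ell t=2n+(\ell-1)t<2n+2(\ell-1)c=2e.
\]
Hence $\lambda(\eta)=0$.

\textit{Second step: its restriction to $F$.} We compute in $H^*_C(F)=H^*(F)\otimes H^*(C)$. The morphism $\Phi$ sends $F$ into the diagonal of $B^\ell$, and so defines a morphism $\Phi_0\colon F\to B$. The class $s^*\omega$ restricts to $(s|_F)^*\omega\otimes1$. By Lemma~\ref{external}, the class $\Phi^*\St(y_j)$ restricts to $\Phi_0^*y_j\otimes w$ modulo $H^{\geqslant2}(F)\otimes H^*(C)$. Since $r+t=2n$ and $H^i(F)=0$ for $i>2n$, only the product of the leading terms survives:
\[
\eta|_F=\bigl((s|_F)^*\omega\cup\Phi_0^*y_1\cup\dots\cup\Phi_0^*y_t\bigr)\otimes w^t.
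\]
As $\dim(F\setminus Z)<n$, the restriction $H^{2n}(F)\to H^{2n}(Z)=\FF_\ell$ is an isomorphism. By Proposition~\ref{power}(i), it sends the class in parentheses to the pullback of \eqref{nonzero}, which is nonzero. It follows that the restriction of $\eta w^{2c-t}\in H^{2e}_C(T)$ generates the line
\begin{equation}\label{line}
H^{2n}(F)\otimes H^{2e-2n}(C).
\end{equation}

\textit{Third step: comparison with the class of a point.} Let $z\in U(k)$. By Proposition~\ref{power}(ii), both $T$ and $F$ are smooth at $z$. Lemma~\ref{trace}(ii) provides a class $\kappa\in H^{2e}_C(T)$ with $\lambda(\kappa)=1$ whose restriction to $F$ lies in the line \eqref{line}. There is thus a scalar $b\in\FF_\ell$ such that $\kappa-b\,\eta w^{2c-t}$ vanishes on $F$. Restriction to $F$ is injective in degrees greater than $2e$ by Lemma~\ref{localization}, so
\[
\kappa w=b\,\eta w^{2c-t+1}.
\]
Applying the $H^*(C)$-linear map $\lambda$ gives $w=b\,\lambda(\eta)w^{2c-t+1}=0$, a contradiction.
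\end{proof}

\subsection{A degree formula}

In this subsection, $m\geqslant2$ is any integer invertible in $k$.

\subsubsection*{The localization theorem}

For a $k$-scheme $T$ of finite type with an action of $C$, let $G_0^C(T)$ be the Grothendieck group of equivariant coherent sheaves. It is a module over the representation ring $R(C)=\ZZ[\chi_0]/(\chi_0^m-1)$, where $\chi_0$ is a faithful character. Let $\zeta\in\mathbb{C}$ be a primitive $m$-th root of unity. We send $\chi_0$ to $\zeta$ and put
\[
G(T)=G_0^C(T)\otimes_{R(C)}\QQ(\zeta).
\]
The following result is the localization theorem behind the Lefschetz formula of Baum, Fulton and Quart \cite{BFQ79}. We quote it from Thomason, for the diagonalizable group $C\cong\mu_m$ and the prime ideal $\ker(R(C)\to\QQ(\zeta))$.

\begin{theorem}[{\cite[Théorème~2.1]{Tho92}}]\label{thomason}
Let $T$ be a projective $k$-scheme with an action of $C$, and let $i\colon F\to T$ be the inclusion of the fixed locus. Then $i_*\colon G(F)\to G(T)$ is an isomorphism.
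\end{theorem}

By dévissage, one may give $F$ its reduced structure. Since $C$ acts trivially on $F$, the vector space $G(F)$ is spanned by the classes $[\OO_V]$ of the subvarieties $V\subset F$, with the trivial action.

\subsubsection*{Divisibility of intersection numbers}

\begin{theorem}\label{degree}
Let $m$, $\alpha$ and $\beta$ be as in Notation~\ref{setting}. Let $X$ be a projective variety of dimension $n$ and let $\varphi\colon X\to B$ be a morphism. Let $L/k(X)$ be an extension of degree $N$ over which $\alpha_X$ has essential dimension at most $d$, where $d\leqslant n$. Then, for every $\xi\in\CH^n(A)$,
\[
m^{n-d}\quad\text{divides}\quad N\cdot\deg\bigl((\beta\circ\varphi)_*[X]\cdot\xi\bigr).
\]
\end{theorem}

\begin{proof}
Let $\pi\colon Z\to X$ be given by Lemma~\ref{smoothing}, of degree $Nq$ with $q$ prime to $m$. Let $T$, $P$, $F$, $s$ and $c=n-d$ be given by Proposition~\ref{power} for $(Z,\varphi\circ\pi)$. By Theorem~\ref{thomason} and Proposition~\ref{power}(i), we can write
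\begin{equation}\label{decomposition}
[\OO_T]=b\,[\OO_Z]+\sum_jb_j[\OO_{V_j}]\quad\text{in }G(T),
\end{equation}
where $b,b_j\in\QQ(\zeta)$ and the $V_j\subset F$ are subvarieties of dimension less than $n$.

\textit{First step: we show that $b=m^{-c}$.} Restrict \eqref{decomposition} to the smooth open subset $P$, take the derived pullback to $U$, and then take the fibre at the generic point of $U$. This defines a linear form $G(T)\to\QQ(\zeta)$. It sends $[\OO_T]$ to $1$ and each $[\OO_{V_j}]$ to $0$. If $\mathcal{N}$ is the conormal bundle of $U$ in $P$, then $\mathcal{T}or^{\OO_P}_i(\OO_U,\OO_U)=\Lambda^i\mathcal{N}$. By Proposition~\ref{power}(ii), the class $[\OO_Z]$ is therefore sent to
\[
\prod_{j=1}^{m-1}(1-\zeta^j)^c=m^c.
\]
Hence $1=bm^c$.

\textit{Second step: integrality.} By taking a combination of structure sheaves of subvarieties, choose $E\in K_0(A)$ whose Chern character is $\xi$ plus terms of codimension greater than $n$. Since $s$ is invariant, $s^*E$ is a virtual equivariant vector bundle on $T$, and $C$ acts trivially on its restriction to $F$. The equivariant Euler characteristic
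\[
\mathcal{F}\longmapsto\sum_i(-1)^i\bigl[H^i_{\mathrm{Zar}}(T,\mathcal{F}\otimes s^*E)\bigr]\in R(C)
\]
induces a linear form $\theta\colon G(T)\to\QQ(\zeta)$ such that $\theta([\OO_T])\in\ZZ[\zeta]$.

For a subvariety $V\subset F$, the number $\theta([\OO_V])$ is the ordinary Euler characteristic of $s^*E$ on $V$. By the Riemann--Roch theorem for singular varieties \cite[Corollary~18.3.1]{Ful98}, it equals $\int_V\operatorname{ch}(s^*E)\cap\operatorname{Td}(V)$, where $\operatorname{Td}(V)$ is $[V]$ plus terms of lower dimension. It is thus zero if $\dim V<n$, and it is $\deg(s_*[Z]\cdot\xi)$ if $V=Z$. Since $s|_Z=\beta\circ\varphi\circ\pi$, applying $\theta$ to \eqref{decomposition} gives
\[
\theta([\OO_T])=m^{-c}\,Nq\,\deg\bigl((\beta\circ\varphi)_*[X]\cdot\xi\bigr).
\]
This number lies in $\ZZ[\zeta]\cap\QQ=\ZZ$. As $q$ is prime to $m$, the theorem follows.
\end{proof}

\section{Incompressibility of isogenies}

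We now answer Question~\ref{question}. We then show that our bound is attained for supersingular abelian varieties, and we turn to covers of other projective varieties.

\subsection{The question for arbitrary abelian varieties}

\subsubsection*{The case of separable isogenies}

\begin{theorem}\label{isogeny}
Let $\alpha\colon A\to B$ be a separable isogeny of abelian varieties over $k$, and let $\ell\neq p$ be a prime. Then $\ed_\ell(\alpha)\geqslant\frac12\rk_\ell(\ker\alpha)$.
\end{theorem}

\begin{proof}
Put $\Gamma=\ker\alpha$, $r=\rk_\ell\Gamma$ and $g=\dim A$. By Lemma~\ref{descent}, we may replace $A$ by $A/\ell\Gamma$. We are then in the setting of Notation~\ref{setting}, with $m=\ell$ and $\Gamma\cong(\ZZ/\ell)^r$.

The cokernel of $T_\ell\beta\colon T_\ell B\to T_\ell A$ is isomorphic to
\[
\ker\beta\cong A[\ell]/\Gamma\cong(\ZZ/\ell)^{2g-r}.
\]
Hence $\beta^*\colon H^1(A)\to H^1(B)$ has rank $r$. Choose $u_1,\dots,u_r\in H^1(A)$ and $y_1,\dots,y_{2g-r}\in H^1(B)$ such that the $\beta^*u_i$ and the $y_j$ together form a basis of $H^1(B)$. The product of this basis is nonzero in $H^{2g}(B)$. We conclude by Theorem~\ref{cohomological}, applied with $X=B$, $\varphi=\mathrm{id}$ and $\omega=u_1\cup\dots\cup u_r$.
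\end{proof}

\subsubsection*{The case of multiplication maps}

\begin{theorem}\label{brosnan}
Let $A$ be an abelian variety over $k$. Then $[m]\colon A\to A$ is incompressible for every $m\geqslant2$, and $[\ell]$ is $\ell$-incompressible for every prime $\ell$, including $\ell=p$.
\end{theorem}

\begin{proof}
Put $g=\dim A$. If $m$ is invertible in $k$ and $\ell$ is a prime factor of $m$, then $\rk_\ell A[m]=2g$. Theorem~\ref{isogeny} gives $\ed([m])=\ed_\ell([m])=g$.

Suppose now that $p>0$ divides $m$. It suffices to prove that $\ed_p([m])=g$. Let $E/K$ be the extension of function fields defined by $[m]$. The differential of $[m]$ is zero, so $\Omega_{E/K}=\Omega_{E/k}$ has dimension $g$. Let $L/K$ be a finite extension of degree prime to $p$, and suppose that $E\otimes_KL\cong E_0\otimes_{K_0}L$ with $\operatorname{trdeg}_kK_0=d$. Since $L/K$ is separable, $E\otimes_KL$ is reduced, and so is $E_0$. Thus $E_0$ is a product of finitely generated fields of transcendence degree $d$ over the perfect field $k$, and $\Omega_{E_0/k}$ is free of rank $d$. Its quotient $\Omega_{E_0/K_0}$ is generated by $d$ elements and becomes free of rank $g$ after base change to $L$. Hence $d\geqslant g$.
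\end{proof}

\begin{theorem}\label{accessory}
Let $A$ be an abelian variety of dimension $g$ over $k$, and let $m\geqslant2$ be invertible in $k$. Let $L/k(A)$ be an extension of degree $N$ over which $[m]$ has essential dimension $d$. Then $m^{g-d}$ divides $N$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{degree} with $\alpha=[m]$, $X=A$ and $\varphi=\beta=\mathrm{id}$, taking for $\xi$ the class of a point.
\end{proof}

\begin{remark}\label{exponent}
Theorem~\ref{accessory} gives a second proof of the separable case of Theorem~\ref{brosnan}, which does not use étale cohomology. Its exponent cannot be raised beyond $2(g-d)$. Indeed, if $A=A_1\times A_2$ with $\dim A_2=d$, then the base change by $[m]\times\mathrm{id}$ has degree $m^{2(g-d)}$ and lowers the essential dimension of $[m]$ to $d$.
\end{remark}

\subsection{Supersingular abelian varieties}

\begin{theorem}\label{supersingular}
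Suppose that $p>0$. Let $A$ be a supersingular abelian variety over $k$ and let $\alpha\colon A\to B$ be a separable isogeny. Then $\ed(\alpha)=\lceil\frac12\rk(\ker\alpha)\rceil$.
\end{theorem}

\begin{proof}
Put $\Gamma=\ker\alpha$, $g=\dim A$ and $r=\lceil\frac12\rk\Gamma\rceil$. Since $A(k)$ has no $p$-torsion, the exponent $m$ of $\Gamma$ is prime to $p$. Theorem~\ref{isogeny}, applied to each prime factor of $m$, gives $\ed(\alpha)\geqslant r$.

By definition, $A$ is isogenous to $E^g$ for a supersingular elliptic curve $E$. Hence $\Hom(A,E)$ is free of rank $4g$. The map
\[
\Hom(A,E)/m\longrightarrow\Hom(A[m],E[m])
\]
is injective, because a homomorphism that kills $A[m]$ factors through $[m]$. Both groups have order $m^{4g}$, so the map is bijective.

Choose an embedding of $\Gamma$ in $E^r[m]\cong(\ZZ/m)^{2r}$. It extends to a homomorphism $A[m]\to E^r[m]$, since $\ZZ/m$ is an injective module over itself. By the above, it is the restriction of a homomorphism $h\colon A\to E^r$. As $h$ is $\Gamma$-equivariant, $\alpha$ is the pullback of the $\Gamma$-torsor $E^r\to E^r/h(\Gamma)$. Hence $\ed(\alpha)\leqslant r$.
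\end{proof}

\subsection{Some applications}\label{applications}

Let $X$ be a projective variety of dimension $n$ and let $a\colon X\to A$ be a morphism to an abelian variety, for instance an Albanese morphism. For $m\geqslant2$ invertible in $k$, we write $[m]_X$ for the pullback of $[m]$ by $a$.

\begin{corollary}
Let $X$ and $a$ be as above, and let $\ell\neq p$ be a prime. If $a^*\colon H^{2n}(A)\to H^{2n}(X)$ is nonzero, then $[\ell]_X$ is $\ell$-incompressible. This holds for every $\ell\neq p$ in each of the following cases:
\begin{enumerate}
\item[\textup{(i)}] $X$ is a product of smooth projective curves of positive genus, and $a$ is its Albanese morphism;
\item[\textup{(ii)}] $a$ is the inclusion of an irreducible theta divisor in a principally polarized abelian variety.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion is Theorem~\ref{cohomological} with $\alpha=[\ell]$ and $t=0$. In case (i), the ring $H^*(X)$ is generated by $H^1(X)=a^*H^1(A)$. In case (ii), the class of $X$ in $H^2(A)$ corresponds to the perfect Weil pairing on $A[\ell]$. It is therefore nonzero, and we conclude by Poincaré duality.
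\end{proof}

For arbitrary $X$, the essential dimension of $[m]_X$ can be smaller than $\dim a(X)$, even when $a$ is the Albanese morphism \cite[Example~18]{KZ24}. The degree formula shows that this happens only for the divisors of an explicit integer. In characteristic zero and for large primes, a result of this kind is due to Farb, Kisin and Wolfson \cite[\S2.3]{FKW24}.

\begin{theorem}
Let $X$ and $a$ be as above, and put $r=\dim a(X)$. Let $H$ be a very ample divisor class on $X$, let $h$ be an ample divisor class on $A$, and let $\delta$ be the positive integer $(H^{n-r}\cdot a^*h^r)$.
\begin{enumerate}
\item[\textup{(i)}] If $m\geqslant2$ is invertible in $k$ and does not divide $\delta$, then $\ed([m]_X)=r$.
\item[\textup{(ii)}] If $\ell\neq p$ is a prime that does not divide $\delta$, then $\ed_\ell([\ell]_X)=r$.
\end{enumerate}
\end{theorem}

\begin{proof}
The cover $[m]_X$ is pulled back from $a(X)$, so its essential dimension is at most $r$. Let $L/k(X)$ be an extension of degree $N$ over which it has essential dimension $d\leqslant r$. Both assertions follow once we show that $m^{r-d}$ divides $N\delta$.

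Let $\pi\colon Z\to X$ be the normalization of $X$ in $L$. By Lemma~\ref{descent}, there is a dense open subset $U\subset Z$ on which the torsor $[m]_Z$ is pulled back from a variety of dimension $d$. The linear system $|\pi^*H|$ has no base points. Hence $n-r$ general members cut $Z$ in dimension $r$, and cut $Z\setminus U$ in dimension less than $r$. The class $(\pi^*H)^{n-r}\cap[Z]$ is thus represented by a cycle $\sum_jn_j[V_j]$, where each $V_j$ is a subvariety of dimension $r$ that meets $U$.

For each $j$, we then have $\ed([m]_{V_j})\leqslant d$. Theorem~\ref{degree}, applied to $V_j$ with $\xi=h^r$ and the trivial field extension, shows that $m^{r-d}$ divides $(V_j\cdot\pi^*a^*h^r)$. By the projection formula, $\sum_jn_j(V_j\cdot\pi^*a^*h^r)=N\delta$. This concludes the proof.
\end{proof}

\section*{\normalfont\textsc{Appendix}}

We prove here the standard facts of Smith theory used in Section~\ref{sec2}, in the form needed for singular schemes.

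Let $\ell\neq p$ be a prime. Let $C=\ZZ/\ell$ act on a reduced projective $k$-scheme $T$ of pure dimension $e$, with reduced fixed locus $F$. The complex $R\Gamma(T,\FF_\ell)$ is an object of the derived category of $\FF_\ell[C]$-modules, and
\[
H^*_C(T)=H^*\bigl(C,R\Gamma(T,\FF_\ell)\bigr).
\]
Since the action on $F$ is trivial, we have $H^*_C(F)=H^*(F)\otimes H^*(C)$, and the same holds for cohomology with supports.

\begin{alemma}\label{localization}
The restriction $H^i_C(T)\to H^i_C(F)$ is injective for $i>2e$.
\end{alemma}

\begin{proof}
Let $j\colon T\setminus F\to T$ be the inclusion. By the long exact sequence of the pair, it suffices to show that $H^i_C(T,j_!\FF_\ell)=0$ for $i>2e$. Let $\nu\colon T\to T/C$ be the quotient map, which is finite. As $\ell$ is prime, $C$ acts freely on $T\setminus F$. Each stalk of $\nu_*j_!\FF_\ell$ is therefore either zero or isomorphic to $\FF_\ell[C]$, and has no higher group cohomology. Hence
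\[
H^i_C(T,j_!\FF_\ell)=H^i\bigl(T/C,(\nu_*j_!\FF_\ell)^C\bigr).
\]
This group vanishes for $i>2e$, since $T/C$ has dimension $e$.
\end{proof}

\begin{alemma}\label{trace}
There is an $H^*(C)$-linear map $\lambda\colon H^*_C(T)\to H^{*-2e}(C)$ with the following properties.
\begin{enumerate}
\item[\textup{(i)}] It vanishes in degrees less than $2e$.
\item[\textup{(ii)}] Let $z\in F(k)$ be a point at which $T$ is smooth and $F$ is smooth of dimension $n$. Then there is a class $\kappa\in H^{2e}_C(T)$ such that $\lambda(\kappa)=1$ and $\kappa|_F\in H^{2n}(F)\otimes H^{2e-2n}(C)$.
\end{enumerate}
\end{alemma}

\begin{proof}
The complex $R\Gamma(T,\FF_\ell)$ has no cohomology above degree $2e$, and the trace $H^{2e}(T)\to\FF_\ell$ is $C$-invariant. We obtain morphisms
\[
R\Gamma(T,\FF_\ell)\longrightarrow H^{2e}(T)[-2e]\longrightarrow\FF_\ell[-2e]
\]
in the derived category of $\FF_\ell[C]$-modules, and we define $\lambda$ by applying $H^*(C,-)$ to their composite. Assertion (i) is then clear. In degree $2e$, the map $\lambda$ is the trace of the underlying non-equivariant class.

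For (ii), purity shows that the local cohomology $H^*_z(T)$ is a line concentrated in degree $2e$. The $\ell$-group $C$ acts trivially on this line, so $H^{2e}_{C,z}(T)=H^{2e}_z(T)$. Let $\kappa\in H^{2e}_C(T)$ be the image of the cycle class of $z$. It satisfies $\lambda(\kappa)=1$. Its restriction to $F$ comes from $H^{2e}_{C,z}(F)$, and purity on $F$ identifies this group with $H^{2n}_z(F)\otimes H^{2e-2n}(C)$.
\end{proof}

\end{document}
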